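\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bv}{\mathbf v}
\newcommand{\PP}{\textup{\textsf{P}}}
\newcommand{\NP}{\textup{\textsf{NP}}}
\newcommand{\SP}{\textup{\textsf{\#P}}}
\newcommand{\TMD}{\textup{\textsc{TMD}}}
\newcommand{\SSUM}{\textup{\textsc{SUBSET SUM}}}
\newcommand{\htr}{\operatorname{htr}}
\newcommand{\ve}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\problemdef}[3]{\par\medskip\noindent
\begin{tabular}{p{0.11\textwidth}p{0.8\textwidth}}
\multicolumn{2}{l}{#1}\\
\textbf{Input:} & #2\\
\textbf{Decide:} & #3
\end{tabular}\par\medskip}

\title{The Table Maker's Dilemma is hard}
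\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To round a function correctly, one needs to know how close its values at floating-point arguments come to a rounding breakpoint. We prove that finding the closest approach over a given interval of arguments is $\NP$-hard, for every fixed $C^3$ function which is polynomial time computable and not affine. The reduction preserves the number of solutions, and shows that partial sums in the Gauss circle and Dirichlet divisor problems are $\SP$-complete. We also prove that counting integer points in a ball is $\SP$-complete in every fixed dimension $d\ge 7$. Under randomized reductions, the same holds for disks, and for the affine images of any fixed semialgebraic convex body other than a polytope.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Outline of the results}
A \emph{floating-point number of precision~$p$} is a number $k\,2^{e-p}$, where $k,e\in\Z$ and $2^{p-1}\le |k|<2^p$. The \emph{hardness to round} of a real number $y$ with $2^{e-1}\le |y|<2^e$ is
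$$
\htr_p(y) \;=\; -\log_2 \bigl\|\,2^{p-e}y-\beta\,\bigr\|.
$$
Here $\|\cdot\|$ is the distance to the nearest integer, $\beta=0$ for the directed roundings, and $\beta=\frac12$ for rounding to nearest. This is the number of bits of~$y$, beyond the first~$p$, that one needs in order to round~$y$ correctly.

Fix a function $f$, such as $\exp$, $\log$ or $\sin$. The \emph{Table Maker's Dilemma} is the problem of determining how many extra bits suffice for all arguments in an interval~$I$. Let $\htr_p(f,I)$ be the supremum of $\htr_p(f(x))$ over the floating-point numbers $x\in I$ of precision~$p$ with $f(x)\neq0$.

\problemdef{$\TMD(f)$}
{A precision $p$ in unary, a rational interval $I$, and an integer $\mu$.}
{Is $\htr_p(f,I)\ge\mu$?}

Algorithms for this problem have been developed since the 1990s, because correctly rounded mathematical libraries depend on them (see~\cite{BHMZ,BH}). All of them take time exponential in~$p$. To our knowledge, neither a polynomial time algorithm nor a hardness result was known for any of the standard transcendental functions.

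We settle this question for all such functions at once. We show that $\TMD(f)$ is $\NP$-hard whenever $f$ is smooth, efficiently computable and not affine (Theorem~\ref{th:TMD}). This remains true for intervals only slightly longer than those on which the existing algorithms replace $f$ by a linear function.

Geometrically, $\TMD(f)$ asks for an integer point close to an arc of a dilate of the graph of~$f$. We show that \emph{every} large dilate of a curved graph has an arc on which the nearby integer points correspond to the solutions of a prescribed instance of $\SSUM$, and that this arc can be found in polynomial time (Theorem~\ref{th:main}).

The same point of view answers a second question. Barvinok~\cite{Bar} showed that integer points in a rational polytope of fixed dimension can be counted in polynomial time. Is there a curved convex body, for example a ball, for which this is also possible? We show that there is no semialgebraic one, unless all of~$\SP$ has randomized polynomial time algorithms (Theorems~\ref{th:body} and~\ref{th:ball}).

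\subsection{Precise statements}
Let $f$ be a real function on a compact interval $I_f$ with rational endpoints. We call $f$ \emph{admissible} if it is of class~$C^3$, is not affine, and is polynomial time computable. The last condition means that for rational $x\in I_f$, the value $f(x)$ can be found to within $2^{-j}$ in time polynomial in $j$ and the length of~$x$. The functions $\exp$, $\log$, $\sin$, $\cos$, $\sqrt x$, $1/x$ and $x^2$ are admissible on every such interval on which they are smooth.

\begin{thm}\label{th:TMD}
Fix an admissible function $f$ and a rounding mode. Then $\TMD(f)$ is $\NP$-hard. Moreover, for every fixed $0<\delta<\frac1{24}$, it is $\NP$-hard to distinguish between
$$
\htr_p(f,I)\,\ge\,\bigl(\tfrac5{12}-\delta\bigr)p
\qquad\text{and}\qquad
\htr_p(f,I)\,\le\,\bigl(\tfrac13+\delta\bigr)p,
$$
even when $I$ contains at most $2^{(1/3+\delta)p}$ floating-point numbers of precision~$p$.
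\end{thm}

In particular, it is $\NP$-hard to approximate $\htr_p(f,I)$ within any constant factor below~$5/4$. Theorem~\ref{th:TMD} follows from a more precise statement, in which the scale need not be a power of two. We write $\nu(\cS)$ for the number of solutions of an instance $\cS$ of $\SSUM$.

\begin{thm}[Main result]\label{th:main}
Fix an admissible function $f$, a rational number $\beta$, and $0<\delta<\frac1{24}$. Given an instance $\cS$ of $\SSUM$, one can compute in polynomial time an integer $n_0$ with the following property. Given any integer $n\ge n_0$ in binary, one can compute in polynomial time an integer interval $J\subset nI_f$ with $|J|\le n^{1/3+\delta}$, such that
$$
0\;<\;\bigl\|nf(k/n)-\beta\bigr\|\;\le\; n^{-5/12+\delta}
$$
for exactly $\nu(\cS)$ integers $k\in J$, and
$$
\bigl\|nf(k/n)-\beta\bigr\|\;\ge\; n^{-1/3-\delta}
$$
for all other $k\in J$.
\end{thm}

The proof begins with a construction of Manders and Adleman~\cite{MA}, which stores $\cS$ in a single congruence $x^2\equiv c \pmod N$. We then choose a basis of~$\Z^2$ in which a part of the dilated graph is very steep. Along this part, each derivative is much smaller than the previous one. This lets us adjust the second derivative, then the slope modulo~$1$, and then the value modulo~$1$, each step barely disturbing the earlier ones. On the resulting arc, the curve imitates the parabola $(c-x^2)/N$ modulo~$1$.

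\subsection{Applications to counting integer points}
For a rational number $r>0$ and an integer interval $J\subset rI_f$, let
$$
\Sigma_f(r,J)\;=\;\sum_{k\in J}\,\bigl\lfloor rf(k/r)\bigr\rfloor .
$$
When $f$ is positive, this counts the integer points under an arc of the dilated graph.

\begin{thm}\label{th:sums}
Fix an admissible function $f$ and $\delta>0$. Computing $\Sigma_f(r,J)$ is $\SP$-hard, even when $|J|\le r^{1/3+\delta}$.
\end{thm}

For semialgebraic $f$, the exponent $1/3$ in the length of the interval is sharp, both here and in Theorem~\ref{th:TMD} (see \S\ref{ss:sharp}). The hyperbola and the circle give the partial sums in the problems of Dirichlet and Gauss:

\begin{cor}\label{cor:GD}
Given positive integers $n$ and $m\le\sqrt n$, computing either of the following sums is $\SP$-complete:
$$
\sum_{k=1}^m\,\Bigl\lfloor \frac nk\Bigr\rfloor\,,\qquad\qquad
\sum_{k=1}^m\,\Bigl\lfloor \sqrt{n-k^2}\,\Bigr\rfloor .
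$$
\end{cor}

In these results we are allowed to cut out an arc. Next we consider whole convex bodies. A \emph{semialgebraic convex body} is a compact convex set with nonempty interior, defined by a Boolean combination of polynomial inequalities with rational coefficients. The following is a converse to Barvinok's theorem.

\begin{thm}\label{th:body}
Fix a semialgebraic convex body $K\subset\R^d$ which is not a polytope. Given an invertible rational affine map~$\Lambda$, computing $|\Lambda(K)\cap\Z^d|$ is $\SP$-complete under bounded-error randomized reductions.
\end{thm}

For the Euclidean ball, translations and dilations are enough.

\begin{thm}\label{th:ball}
Fix $d\ge7$. Given $\mathbf z\in\Q^d$ and a positive $\rho\in\Q$, computing
$$
\#\bigl\{\,\bv\in\Z^d \;:\; |\bv-\mathbf z|^2\le\rho\,\bigr\}
$$
is $\SP$-complete. For $2\le d\le 6$, it is $\SP$-complete under zero-error randomized reductions.
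\end{thm}

\subsection{Historical overview}
The name of the Table Maker's Dilemma is due to Kahan. The first method that was practical in double precision was found by Lef\`evre, and was used by Lef\`evre and Muller to list the worst cases of several elementary functions~\cite{LMT,LM}. It cuts the domain into pieces with about $2^{p/3}$ arguments each, and uses a variant of Euclid's algorithm on every piece. Elkies~\cite{Elk} gave a related method for rational points near curves.

Stehl\'e, Lef\`evre and Zimmermann~\cite{SLZ} used Coppersmith's method to treat longer pieces when $\mu$ is large. Recently, Brisebarre and Hanrot~\cite{BH} obtained a substantial speedup, and Morrison and Kourtis~\cite{MK} applied quantum search to the problem. We refer to~\cite{BHMZ} for a survey.

On the negative side, Manders and Adleman~\cite{MA} proved that it is $\NP$-complete to decide whether a quadratic congruence has a solution below a given bound. This is the closest earlier result to ours. It shows that integer points near a curve are hard to find when the curve is a parabola \emph{given in the input}. It has been used in this way for polynomial optimization~\cite{DHKW} and for reverse convex sets~\cite[Example~22]{HG}. In $\TMD(f)$ the curve is fixed, and the input can only select a scale and an arc.

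For the existence of integer points, curvature is no obstacle. Lenstra's polynomial time algorithm in fixed dimension~\cite{Len} was extended to convex semialgebraic sets by Khachiyan and Porkolab~\cite{KP}. No such extension was found for Barvinok's algorithm. The algorithms for the divisor sum in~\cite{TCH,Sla} take time exponential in $\log n$.

It was known that counting integer points in a four-dimensional ball is at least as hard as factoring, by Jacobi's four-square formula and a randomized reduction from~\cite{BMS} (see also~\cite{DL}). Deciding whether a given arc of the circle $x^2+y^2=n$ contains an integer point is $\NP$-hard under randomized reductions (see~\cite{PS}). Sardari~\cite{Sar} proved a related conditional result for spheres with congruence conditions. The use of Gaussian primes in \S\ref{ss:disk} comes from this line of work. The main new point of Theorem~\ref{th:ball} is that for $d\ge 7$ neither randomness nor conjectures are needed.

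\section{Notations}

\begin{itemize}[leftmargin=1.5em]
\item[] We write $\{x\}=x-\floor{x}$, and $\|x\|$ for the distance from $x$ to $\Z$.
\item[] The Euclidean length of a vector $\bv$ is $|\bv|$.
\item[] An \emph{integer interval} is a set $J=[A,B]\cap\Z$, and $|J|$ is its cardinality.
\item[] Numbers in the input are in binary, except for the precision~$p$.
\item[] Hardness for $\NP$ refers to many-one reductions, and for $\SP$ to Turing reductions. They are deterministic unless stated otherwise.
\item[] For nonnegative quantities, $U\ll V$ means $U=O(V)$, and $U\asymp V$ means $U\ll V\ll U$.
\item[] Implied constants depend only on the fixed function or the fixed body.
\end{itemize}

\section{Subset sums and quadratic congruences}\label{sec:MA}

All our reductions start from the following problem.

\problemdef{$\SSUM$}
{Positive integers $u_1,\dots,u_k$ and $u\le u_1+\dots+u_k$.}
{Is there a set of indices $i$ for which the $u_i$ add up to $u$?}

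This problem is $\NP$-complete~\cite{GJ}, and computing the number $\nu=\nu(\cS)$ of such sets is $\SP$-complete (see e.g.~\cite{FH}).

It is convenient to use signs instead of subsets. Let $m=k+2$, and put
$$
(w_1,\dots,w_m)=(5u_1,\dots,5u_k,1,1),\qquad W=\sum_{i=1}^m w_i,\qquad z=10u-W .
$$
A subset of the $w_i$ with sum $5u$ contains neither of the last two terms. Hence
\begin{equation}\label{eq:signs}
\nu\;=\;\#\Bigl\{\ve\in\{\pm1\}^m:\ \sum_{i=1}^m\ve_iw_i=z\Bigr\},
\qquad m\ge3,\quad |z|\le W,\quad 5\nmid z .
\end{equation}

The next lemma is the construction of Manders and Adleman~\cite{MA}. We give the proof because we need the exact number of solutions and a few side conditions.

\begin{lem}\label{lem:MA}
Given $\cS$, one can compute in polynomial time integers $N,c,H$ with $0<c<N$ and $0<H<N\le H^2$, such that the congruence
\begin{equation}\label{eq:cong}
x^2\equiv c \pmod N
\end{equation}
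has exactly $\nu$ solutions with $1\le x\le H$, and no solutions with $H<x\le 2H$. One can also compute coprime integers $\alpha_1,\alpha_2$ with $N=\alpha_1^2+\alpha_2^2$, and $N$ can be made larger than any given constant.
\end{lem}

\begin{proof}
Let $M$ be the least power of $5$ which exceeds both $2W$ and the given constant. Let $p_1,\dots,p_m$ be the first $m$ primes which are $1$ modulo~$4$ and larger than~$5$. They are bounded by a polynomial in~$m$. Let $P_i$ be the least power of $p_i$ exceeding $6mM$, and let $P=P_1\cdots P_m$.

There are two integers $e_i\in[1,2M]$ with $e_iP/P_i\equiv w_i \pmod M$. They differ by~$M$, so we can choose one which is not divisible by~$p_i$. Put
$$
\theta_i=e_iP/P_i,\qquad H=\theta_1+\dots+\theta_m,\qquad N=MP .
$$
Then $H<P/3$, and $H^2\ge\theta_1\theta_2\ge PP_3>N$. Define $c\in[0,N)$ by
$$
c\equiv H^2 \pmod P,\qquad c\equiv z^2 \pmod M .
$$
We have $c\ne0$, because $5\nmid z$.

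Let $|x|\le 2H$. Since $H\equiv\theta_i \pmod{P_i}$ and $p_i\nmid2\theta_i$, the congruence $x^2\equiv H^2 \pmod{P_i}$ holds if and only if $x\equiv\ve_i\theta_i \pmod{P_i}$ for a sign $\ve_i$, which is then unique. So $x^2\equiv c \pmod P$ if and only if $x\equiv\sum\ve_i\theta_i \pmod P$ for some $\ve\in\{\pm1\}^m$. As $3H<P$, this means that $x=\sum\ve_i\theta_i$. In particular, $|x|\le H$.

Such an $x$ is congruent to $\sum\ve_iw_i$ modulo~$M$. Since $5\nmid 2z$, it satisfies $x^2\equiv c \pmod M$ if and only if $\sum\ve_iw_i\equiv\pm z \pmod M$. As $M>2W$, this means that $\sum\ve_iw_i=\pm z$. Thus \eqref{eq:cong} has exactly $2\nu$ solutions in $[-2H,2H]$. They lie in $[-H,H]$, and half of them are positive.

Finally, each prime factor of $N$ is a product $\pi\overline\pi$ of two non-associate Gaussian primes, found by exhaustive search. Replace it by $\pi$ in the factorization of~$N$. The product $\alpha_1+\mathrm i\alpha_2$ has norm~$N$ and is not divisible by any rational prime.
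\end{proof}

\section{From quadratic congruences to curves}\label{sec:main}

Throughout this section, $f$, $\beta$ and $\delta$ are as in Theorem~\ref{th:main}, and $N,c,H$ are given by Lemma~\ref{lem:MA}. We write
$$
G(X)\;=\;nf(X/n)-\beta,
$$
and let $\Gamma$ be the curve $Y=G(X)$.

\subsection{A change of basis}
Since $f$ is not affine, there is an open interval on which $f''\neq0$. On this interval $f'$ takes a rational value. Fix an interior point $x_0$ of $I_f$ with
$$
f''(x_0)\ne0,\qquad f'(x_0)=a/b,\qquad b\ge1,\quad \gcd(a,b)=1 .
$$
Let $\sigma=\pm1$ be the sign of $f''(x_0)$, and fix integers $a',b'$ with $aa'+bb'=1$. We use the coordinates $(s,t)$ given by
\begin{equation}\label{eq:coord}
\begin{aligned}
s&=b'X+a'Y, &\qquad t&=\sigma(bY-aX),\\
X&=bs-\sigma a't, &\qquad Y&=as+\sigma b't .
\end{aligned}
\end{equation}
Note that $(X,Y)\in\Z^2$ if and only if $(s,t)\in\Z^2$.

Along the graph of~$f$, at the point $x=x_0$, we have
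$$
\frac{ds}{dx}=\frac1b,\qquad \frac{dt}{dx}=0,\qquad \frac{d^2t}{dx^2}=b\,|f''(x_0)| .
$$
The curve $\Gamma$ is a translate of the $n$-th dilate of this graph. Let $(s_*,t_*)$ be its point with $X=nx_0$. Near this point, $\Gamma$ has the equation
$$
t-t_*=nF(w),\qquad w=(s-s_*)/n .
$$
Here $F$ is a $C^3$ function which does not depend on~$n$, and $F(0)=F'(0)=0<F''(0)$.

Take the branch $w>0$, and write it as $s=g(t)$. Differentiating, we get
$$
g'=\frac1{F'},\qquad g''=-\frac{F''}{n\,(F')^3},\qquad
g'''=\frac{3(F'')^2-F'F'''}{n^2\,(F')^5},
$$
where the right sides are evaluated at~$w$. For small $w>0$ we have $F\asymp w^2$, $F'\asymp w$, $F''\asymp1$ and $|F'''|\ll1$. Put $\tau=t-t_*$. We conclude that there is a constant $\kappa>0$ such that for $0<\tau\le\kappa n$,
\begin{equation}\label{eq:deriv}
g'(t)\asymp n^{1/2}\tau^{-1/2},\qquad
-g''(t)\asymp n^{1/2}\tau^{-3/2},\qquad
g'''(t)\asymp n^{1/2}\tau^{-5/2}.
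\end{equation}

\subsection{Construction of the arc}
Let $n_0=(CN)^{\lceil 1/\delta\rceil}$, where $C$ is a large integer constant, and let $n\ge n_0$. We use three parameters:
$$
T=n^{1/3}N^{2/3},\qquad q=T/N,\qquad R=(NT)^{1/4}=n^{1/12}N^{5/12}.
$$
Since $n\ge(CN)^{24}$, each of the ratios
\begin{equation}\label{eq:small}
N^2/R,\qquad R^2/T,\qquad T/n,\qquad 1/q
\end{equation}
is as small as we wish when $C$ is large. The implied constants below do not depend on~$C$. Define
$$
h(t)\;=\;g(t)+t^2/N .
$$
We look for $H$ consecutive integers $t$ at which $h(t)$ is very close to $c/N$ modulo~$1$.

\medskip
\begin{enumerate}[leftmargin=4.6em,itemsep=0.6em]

\item[\bf Step 1:]
Let $t_1$ be the solution of $h''(t_1)=0$, that is, of $g''(t_1)=-2/N$. By \eqref{eq:deriv}, it exists, it is unique, and $t_1-t_*\asymp T$. On the interval $U=[t_1,\,t_1+T]$ we have $\tau\asymp T$. Hence
\begin{equation}\label{eq:U}
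g'\asymp q,\qquad h'''\asymp R^{-4}\qquad\text{on }U .
\end{equation}
Integrating from $t_1$, we get for $t\in U$:
$$
h''(t)\asymp(t-t_1)R^{-4},\qquad h'(t)-h'(t_1)\asymp(t-t_1)^2R^{-4}.
$$

\item[\bf Step 2:]
Choose an integer $\ell$ with $1\le\ell-h'(t_1)\le3$. Since $R^2/T$ is small, there is a unique $t_2\in U$ with $h'(t_2)=\ell$, and $t_2-t_1\asymp R^2$. The interval $U'=[t_2,\,t_2+R^2]$ lies in~$U$, and $h''\asymp R^{-2}$ on~$U'$. Let
$$
\psi(t)=h(t)-\ell t-c/N .
$$
Integrating from $t_2$, we get for $t\in U'$:
$$
\psi'(t)\asymp(t-t_2)R^{-2},\qquad \psi(t)-\psi(t_2)\asymp(t-t_2)^2R^{-2}.
$$

\item[\bf Step 3:]
Choose an integer $j$ with $1\le j-\psi(t_2)\le3$. Since $R$ is large, there is a unique $t_3\in U'$ with $\psi(t_3)=j$, and $t_3-t_2\asymp R$. As $N\le R$, the interval $[t_3,\,t_3+4N]$ lies in~$U'$, and $\psi'\asymp1/R$ on it. Therefore,
\begin{equation}\label{eq:flat}
0<\psi(t)-j\ll N/R\qquad\text{for}\quad t_3<t\le t_3+4N .
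\end{equation}

\item[\bf Step 4:]
Choose a multiple $t_0$ of $N$ with $t_3\le t_0\le t_3+2N$. By \eqref{eq:coord}, the point of $\Gamma$ with coordinates $(g(t),t)$ has $X$-coordinate
$$
\xi(t)=b\,g(t)-\sigma a't .
$$
Since $q$ is large, we have $\xi'\asymp q$ on~$U$. Choose integers $A$ and $B$ with
$$
\bigl|A-\xi(t_0+\tfrac12)\bigr|\le1,\qquad \bigl|B-\xi(t_0+H+\tfrac12)\bigr|\le1,
$$
and let $J=[A,B]\cap\Z$.
\end{enumerate}

\subsection{Analysis of the construction}
Let $x\in[1,H]$ be an integer, and put $\Delta_x=\psi(t_0+x)-j$. Since $\ell$ and $j$ are integers and $N$ divides $t_0$, we have
\begin{equation}\label{eq:parabola}
g(t_0+x)\;\equiv\;\frac{c-x^2}{N}+\Delta_x \pmod 1,\qquad 0<\Delta_x\ll \frac NR .
\end{equation}
The bound comes from \eqref{eq:flat}. By \eqref{eq:small}, we may assume that $\Delta_x<1/(2N)$.

Call $x$ a \emph{root} if it satisfies \eqref{eq:cong}. There are exactly $\nu$ roots in $[1,H]$. For a root~$x$, the number $s_x=g(t_0+x)-\Delta_x$ is an integer. For all other $x\in[1,H]$,
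\begin{equation}\label{eq:nonroot}
\|g(t_0+x)\|\;>\;1/(2N).
\end{equation}
For a root $x$, let $Z_x$ be the integer point with $(s,t)=(s_x,\,t_0+x)$, and let $k_x$ be its $X$-coordinate. We now return to the original coordinates.

\begin{lem}\label{lem:back}
The integers $k_x$ are distinct and lie in~$J$. They satisfy
$$
0<\|G(k_x)\|\ll N/(qR).
$$
Every other $k\in J$ satisfies $\|G(k)\|\gg1/T$.
\end{lem}

\begin{proof}
We have $k_x=\xi(t_0+x)-b\Delta_x$. Since $\xi'\asymp q$ and $q$ is large, these integers are distinct and lie in~$J$. For the same reason, every $k\in J$ can be written as
\begin{equation}\label{eq:k}
k=\xi(t'),\qquad t_0+\tfrac14\,\le\, t'\,\le\, t_0+H+\tfrac34 .
\end{equation}
The point $(k,G(k))$ then has coordinates $(s,t)=(g(t'),t')$.

Let $x$ be a root. By \eqref{eq:U}, there is a $t''$ with $g(t'')=s_x$ and $|t''-(t_0+x)|\ll\Delta_x/q$. So $Z_x$ is at distance $O(\Delta_x/q)$ from a point of~$\Gamma$. Since $|G'|\ll1$, the vertical distance from $Z_x$ to $\Gamma$ is also $O(\Delta_x/q)$. This distance is less than $\frac12$, so it equals $\|G(k_x)\|$. It is not zero: otherwise $Z_x$ would lie on the branch $s=g(t)$ by \eqref{eq:k}, contrary to $\Delta_x>0$. This proves the first claim.

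Now let $k\in J$, let $Y$ be an integer nearest to $G(k)$, and let $E=Y-G(k)$. Suppose that $|E|\le\kappa'/T$, where $\kappa'>0$ is a small constant. By \eqref{eq:coord} and \eqref{eq:k}, the integer point $(k,Y)$ has coordinates
$$
s=g(t')+a'E,\qquad t=t'+\sigma bE .
$$
Both are integers, and $|bE|<\frac14$. Hence $t=t_0+x$ for an integer $x\in[1,H]$. By \eqref{eq:U},
$$
|s-g(t)|\;\le\;|a'E|+|g(t')-g(t)|\;\ll\;q\,|E|\;\le\;\kappa'/N .
$$
For $\kappa'$ small enough, this gives $|s-g(t)|<1/(2N)$. By \eqref{eq:nonroot}, $x$ is a root. Then $s=s_x$, and so $k=k_x$. This proves the second claim.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
By \eqref{eq:k}, we have $J\subset nI_f$ and $|J|\ll qH\le T$. Recall that
$$
T=n^{1/3}N^{2/3},\qquad N/(qR)=n^{-5/12}N^{11/12},\qquad n^\delta\ge CN .
$$
For $C$ large, the three inequalities in the theorem follow from this and Lemma~\ref{lem:back}.

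It remains to bound the running time. Since $f$ is $C^3$, the derivatives $f'$ and $f''$ are polynomial time computable by finite differences. The point $x_0$ can then be approximated by bisection. Parametrize the branch by $y=X/n$. The values of $t$, $g$, $g'$ and $g''$ are explicit rational expressions in $n$, $y$, $f(y)$, $f'(y)$ and $f''(y)$. Their denominators involve only $n$ and $bf'(y)-a$, and we have $|bf'(y)-a|\gg n^{-1/2}$ for $1\le\tau\le\kappa n$. So all functions in Steps 1--4 can be evaluated in polynomial time, to within any fixed negative power of~$n$.

Each of $t_1,t_2,t_3$ is a point where a monotone function takes a given value. Within distance $1$ of that point, the derivative of the function lies between $n^{-O(1)}$ and $n^{O(1)}$. Bisection therefore finds $t_1,t_2,t_3$ to within any fixed negative power of~$n$. The integers $\ell$, $j$, $t_0/N$, $A$ and $B$ are each chosen from an interval of length~$2$, so these approximations suffice. \qed

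\subsection{Proof of Theorem~\ref{th:TMD}}
On an interval where $f''\ne0$, the function $f$ takes each value at most twice. So we can shrink $I_f$ until, for some integers $e,e'$ and all $x\in I_f$,
$$
f''(x)\neq0,\qquad 2^{e-1}<|x|<2^e,\qquad 2^{e'-1}<|f(x)|<2^{e'}.
$$
The function $\widetilde f(y)=2^{-e'}f(2^ey)$ is admissible. Apply Theorem~\ref{th:main} to $\widetilde f$, with $n=2^p$ the least power of two above~$n_0$. Note that $p$ is polynomial in the length of~$\cS$.

Let $J=[A,B]\cap\Z$ be the resulting interval, and let $I=[2^{e-p}A,\,2^{e-p}B]$. The floating-point numbers of precision $p$ in $I$ are the numbers $x=2^{e-p}k$ with $k\in J$. For each of them,
$$
\htr_p(f(x))\;=\;-\log_2\bigl\|n\widetilde f(k/n)-\beta\bigr\|.
$$
Thus $\htr_p(f,I)\ge(\frac5{12}-\delta)p$ if $\cS$ has a solution, and $\htr_p(f,I)\le(\frac13+\delta)p$ otherwise. When $C$ is large, an integer $\mu$ lies strictly between these bounds. \qed

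\section{Proof of Theorem~\ref{th:sums} and Corollary~\ref{cor:GD}}

We may assume that $\delta<\frac1{24}$. The derivative of $f(x)-xf'(x)$ is $-xf''(x)$. So there is a closed rational interval $I'$ in the interior of~$I_f$, on which neither $f''(x)$ nor $f(x)-xf'(x)$ vanishes. Apply Theorem~\ref{th:main} to the restriction of $f$ to~$I'$, with $\beta=0$ and with $\delta/2$ in place of~$\delta$. Take for $n$ the least power of $2^8$ which exceeds $n_0$ and a large constant, and consider the rational numbers
$$
r_\pm\;=\;n\pm n^{-3/8}.
$$
We have $J\subset r_\pm I_f$ and $|J|\le r_\pm^{1/3+\delta}$.

Let $k\in J$. The derivative of $r\mapsto rf(k/r)$ equals $f(x)-xf'(x)$ at $x=k/r$. For $r\in[r_-,r_+]$, its absolute value is $\asymp1$, and its sign does not depend on $k$ or~$r$. Hence the segment between the two numbers $r_\pm f(k/r_\pm)$ extends a distance $\asymp n^{-3/8}$ on each side of $nf(k/n)$.

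Note that $\frac13+\delta<\frac38<\frac5{12}-\delta$. By Theorem~\ref{th:main}, for $\nu(\cS)$ values of~$k$ this segment contains exactly one integer, which lies in its interior. For all other $k\in J$ it contains no integer. Therefore,
$$
\bigl|\,\Sigma_f(r_+,J)-\Sigma_f(r_-,J)\,\bigr|\;=\;\nu(\cS),
$$
which proves Theorem~\ref{th:sums}.

For the corollary, take $f(x)=1/x$ and $f(x)=\sqrt{1-x^2}$ on $[\frac12,\frac34]$. If $n'=\floor{r^2}$ and $1\le k\le r$ is an integer, then
$$
\floor{r^2/k}=\floor{n'/k},\qquad
\bigl\lfloor\sqrt{r^2-k^2}\bigr\rfloor=\bigl\lfloor\sqrt{n'-k^2}\bigr\rfloor .
$$
So in both cases $\Sigma_f(r,J)$ is a difference of two sums of the form in the corollary. These sums are in~$\SP$, since they count pairs of positive integers $(k,y)$ with $k\le m$, subject to $ky\le n$ or to $k^2+y^2\le n$. \qed

\section{Proof of Theorem~\ref{th:body}}

Membership of a rational point in $K$ can be tested in polynomial time, so the problem is in~$\SP$. For hardness, we stretch $K$ until a piece of its boundary imitates the parabola $(x^2-c)/N$. We then compare two nearby translates. A small random change in the stretching keeps the rest of the boundary away from integer points.

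\subsection{Reduction to the plane}
The boundary $\partial K$ is a finite disjoint union of connected analytic submanifolds~\cite[\S2.9]{BCR}. Those of dimension $d-1$ are open in $\partial K$, and their union is dense in it. If all of them were flat, then $\partial K$ would be covered by finitely many supporting hyperplanes, and $K$ would be a polytope. So one of them has a point with nonzero normal curvature in some direction.

The corresponding normal $2$-plane meets $\partial K$ transversally in an analytic arc of nonzero curvature. The same is true for all nearby planes, and we choose a rational one. After a rational affine change of coordinates, this plane is $\R^2\times\{0\}$. Now contract the last $d-2$ coordinates until they are less than $1$ in absolute value on~$K$. From here on we only transform the first two coordinates, so all integer points of the resulting bodies lie in the chosen plane. Thus we may assume that $d=2$, and that $\partial K$ contains an analytic arc of nonzero curvature.

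\subsection{Two bodies}
Pick a point of this arc with algebraic coordinates. An affine map with algebraic coefficients moves it to the origin, and gives the arc an equation $y=x^2+\gamma x^3+O(x^4)$. The substitution of $x-\gamma y/2$ for $x$ removes the cubic term. By convexity, all points of the transformed body satisfy $y\gg x^2$.

Let $N,c,H$ be given by Lemma~\ref{lem:MA}, with $N$ large, and put
$$
L=N^{17},\qquad S=N^{-21},\qquad \eta=3SH^2 .
$$
Round the coefficients of the composite affine map to rational numbers, with error $O(L^{-4})$. We get a rational affine image
$$
K_1=\bigl\{(x,y)\;:\;x\in I_1,\ \ \varphi_1(x)\le y\le\varphi_2(x)\bigr\}
$$
of~$K$, which lies in a fixed bounded set and satisfies
\begin{equation}\label{eq:K1}
\begin{aligned}
\varphi_1(x)&=x^2+O(x^4+L^{-4}) &&\text{for $x$ in a fixed neighborhood of $0$},\\
\varphi_1(x)&\gg x^2 &&\text{for } x\in I_1,\ |x|\ge1/L,\\
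\varphi_2(x)&\gg1 &&\text{for } x\in I_1 .
\end{aligned}
\end{equation}
The last bound holds at the endpoints of $I_1$ by the second one, and between them by concavity.

Choose $\lambda$ uniformly at random among the $L^3$ numbers $S(1+i/L^3)$, where $0\le i<L^3$. Let $K'$ be the image of $K_1$ under the map
$$
(x,y)\;\longmapsto\;\Bigl(Lx,\ \bigl(\tfrac1N+\lambda\bigr)L^2y-\tfrac cN\Bigr),
$$
and let $K''=K'-(0,\eta)$. Theorem~\ref{th:body} follows from the next lemma.

\begin{lem}
With probability $1-O(1/N)$, we have $|K''\cap\Z^2|-|K'\cap\Z^2|=2\nu$.
\end{lem}

\begin{proof}
For an integer $k\in LI_1$, the vertical section of $K'$ over $k$ has endpoints
$$
\Phi_i(k)=\bigl(\tfrac1N+\lambda\bigr)D_i(k)-\tfrac cN,
\qquad\text{where}\quad D_i(k)=L^2\varphi_i(k/L),\quad i=1,2 .
$$
Lower this section by $\eta$. It gains an integer point exactly when $\{\Phi_1(k)\}\in(0,\eta]$, and it loses one exactly when $\{\Phi_2(k)\}\in[0,\eta)$.

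First consider the lower endpoints with $|k|\le N^3$. By \eqref{eq:K1}, we have $D_1(k)=k^2+O(N^{-22})$. Hence
$$
\Phi_1(k)\;=\;\frac{k^2-c}{N}+\lambda k^2+O(S/N).
$$
Here $\lambda k^2\le2N^{-15}$, and also $\eta\le3N^{-19}$. If $k^2\not\equiv c \pmod N$, then $\|\Phi_1(k)\|>1/(2N)>\eta$, and no point is gained. If $k^2\equiv c \pmod N$, then $k\ne0$ and
$$
\{\Phi_1(k)\}=\lambda k^2+O(S/N),\qquad S\le\lambda<2S .
$$
This number lies in $(0,\eta]$ when $|k|\le H$, and exceeds $\eta$ when $|k|>2H$. By Lemma~\ref{lem:MA}, the congruence has no solutions in between, and exactly $2\nu$ points are gained.

Now consider any of the $O(L)$ remaining endpoints $\Phi_i(k)$, and write $D=D_i(k)$. By \eqref{eq:K1}, either $|k|>N^3$ and $D\gg k^2$, or $D\gg L^2$. In both cases $D\ll L^2$. As a function of $\lambda$, the endpoint is affine with slope~$D$. So the set of $\lambda\in[S,2S]$ with $\|\Phi_i(k)\|\le\eta$ consists of $O(1+SD)$ intervals, each of length at most $2\eta/D$. The probability of this set is
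$$
\ll\;(1+SD)\Bigl(\frac{\eta}{SD}+\frac1{L^3}\Bigr)\;\ll\;\frac{H^2}{D}+\eta+\frac SL .
$$
The sum of these probabilities over all remaining endpoints is
$$
\ll\;\frac{H^2}{N^3}+\frac{H^2}{L}+L\eta+S\;\ll\;\frac1N .
$$
Outside these events, no other point is gained or lost.
\end{proof}

\section{Proof of Theorem~\ref{th:ball}}

The problem is clearly in~$\SP$. We first give a reduction which needs a list of suitable Gaussian primes. We then show that for $d\ge7$ the counting oracle can find these primes by itself.

\subsection{Sections of a sphere}

\begin{lem}\label{lem:slice}
Let $n$ be a positive integer, and let $\Lambda_0,\dots,\Lambda_r$ be affine functions on $\R^d$ with integer coefficients. The number of $\bv\in\Z^d$ with
$$
|\bv|^2=n,\qquad \Lambda_0(\bv)\le0,\qquad \Lambda_1(\bv)=\dots=\Lambda_r(\bv)=0
$$
is the difference of the numbers of integer points in two balls. Their centers and squared radii are rational, and can be computed in polynomial time.
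\end{lem}

\begin{proof}
Take an integer $B$ which exceeds $2|\Lambda_i(\bv)|$ for all $i$ and all $\bv$ on the sphere $|\bv|^2=n$. Let $\Lambda=\sum_{i=1}^rB^i\Lambda_i$. At an integer point of the sphere, $\Lambda$ is a multiple of~$B$, and it vanishes if and only if $\Lambda_1,\dots,\Lambda_r$ all vanish. So the required number equals the number of integer points of the sphere with $\Lambda+\Lambda_0\le0$, minus the number of those with $\Lambda+1\le0$.

Let $\Psi$ be either $\Lambda+\Lambda_0$ or $\Lambda+1$. Choose a positive integer $B'$ with $|\Psi(\bv)|\le B'(1+|\bv|^2)$ for all~$\bv$. At an integer point off the sphere, we have $1+|\bv|^2\le(n+2)\,\bigl||\bv|^2-n\bigr|$. Now consider the ball
$$
2B'(n+2)\bigl(|\bv|^2-n\bigr)+\Psi(\bv)\;\le\;0 .
$$
Its integer points are all those with $|\bv|^2<n$, together with those on the sphere which satisfy $\Psi\le0$. Points of the first kind cancel in the difference.
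\end{proof}

\subsection{A randomized reduction}\label{ss:disk}
We need the following consequence of the equidistribution of Gaussian primes in narrow sectors, see \cite{Kub,Ric} and the account in~\cite[\S1]{RW}.

\begin{thm}[Kubilius, Ricci]\label{th:sectors}
There are constants $0<\vartheta<\frac12$ and $X_0$ with the following property. Let $X\ge X_0$, and let $\Theta\subset(0,\pi/2)$ be an interval of length $|\Theta|\ge X^{-\vartheta}$. Then the number of Gaussian primes with norm at most $X$ and argument in $\Theta$ is $\gg|\Theta|\,X/\log X$.
\end{thm}

Let $w_1,\dots,w_m$, $W$ and $z$ be as in \eqref{eq:signs}, and put $\omega=1/(2W)$. For each~$i$, compute an interval
$$
\Theta_i\;\subset\;\Bigl[\,\omega w_i-\frac{\omega}{4m},\ \omega w_i+\frac{\omega}{4m}\,\Bigr]\;\subset\;(0,\pi/4)
$$
of length at least $\omega/(4m)$, whose endpoints have rational tangents. A \emph{good list} consists of distinct Gaussian primes $\pi_1,\dots,\pi_m$ with $\arg\pi_i\in\Theta_i$.

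\begin{lem}\label{lem:good}
Fix $d\ge2$. Given a good list, one can compute $\nu$ in polynomial time from the numbers of integer points in two balls in~$\R^d$.
\end{lem}

\begin{proof}
The arguments of the $\pi_i$ lie in $(0,\pi/4)$, so their norms are distinct odd primes. Let $n$ be the product of these norms. By unique factorization, each Gaussian integer of norm $n$ is obtained exactly once by choosing $\pi_i$ or $\overline{\pi}_i$ for every~$i$, and multiplying the product by a unit. Record the choices by a vector $\ve\in\{\pm1\}^m$. The argument of the resulting number is
$$
\frac{\pi j}2+\omega\Bigl(\,\sum_{i=1}^m\ve_iw_i+\zeta\Bigr),\qquad j\in\{0,1,2,3\},\quad|\zeta|\le\tfrac14 .
$$

Compute a rational half-plane which meets the circle $v_1^2+v_2^2=n$ in an arc from $\omega(z-\zeta_1)$ to $\omega(z+\zeta_2)$, for some $\zeta_1,\zeta_2\in[\frac13,\frac23]$. Since $\omega(W+1)<\pi/4$, the arc contains the above point if and only if $j=0$ and $\sum\ve_iw_i=z$. So it contains exactly $\nu$ integer points. Apply Lemma~\ref{lem:slice} with this half-plane and the equations $v_3=\dots=v_d=0$.
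\end{proof}

Take $X=(8mW)^{C}$, where $C$ is a large integer constant. By Theorem~\ref{th:sectors}, each sector $\Theta_i$ contains $\gg|\Theta_i|X/\log X$ Gaussian primes of norm at most~$X$, and this is more than $2m$. In particular, a good list of polynomial length exists.

To find $\pi_i$, pick its real part uniformly in $[1,\sqrt X]\cap\Z$. Then pick its imaginary part uniformly among the $O(|\Theta_i|\sqrt X)$ integers which give an argument in~$\Theta_i$, if there are any. Each Gaussian integer of the sector with norm at most $X$ is drawn with probability $\gg1/(|\Theta_i|X)$. So with probability $\gg1/\log X$ we draw a prime different from $\pi_1,\dots,\pi_{i-1}$. We recognize this by testing the norm for primality~\cite{AKS}.

Thus a good list can be found in expected polynomial time, without error. With Lemma~\ref{lem:good}, this gives a zero-error reduction for every $d\ge2$.

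\subsection{Removing the randomness}

\begin{lem}\label{lem:NP}
Fix $d\ge7$. With an oracle that counts integer points in balls in~$\R^d$, one can decide $\SSUM$ in deterministic polynomial time.
\end{lem}

\begin{proof}
Let $N=\alpha_1^2+\alpha_2^2$, $c$ and $H$ be as in Lemma~\ref{lem:MA}. Choose $c'\equiv c \pmod N$ with $H^2\le c'<H^2+N$. We claim that $\nu>0$ if and only if one of the three equations
\begin{equation}\label{eq:quat}
x^2+N\bigl(y_1^2+y_2^2+y_3^2\bigr)\;=\;c'+jN,\qquad j=0,1,2,
\end{equation}
has a solution in integers.

In any solution, $x$ satisfies \eqref{eq:cong}, and $x^2<H^2+3N\le4H^2$. Hence $\nu>0$ by Lemma~\ref{lem:MA}. Conversely, let $x\in[1,H]$ satisfy \eqref{eq:cong}. Then $y=(c'-x^2)/N$ is a nonnegative integer, and one of $y$, $y+1$, $y+2$ is congruent to $1$ or $2$ modulo~$4$. By Legendre's three-square theorem, that number is a sum of three squares. This proves the claim.

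Since $\alpha_1$ and $\alpha_2$ are coprime, the integer solutions of the linear equations
$$
\alpha_2v_1=\alpha_1v_2,\qquad \alpha_2v_3=\alpha_1v_4,\qquad \alpha_2v_5=\alpha_1v_6,\qquad v_8=\dots=v_d=0
$$
are the vectors
$$
\bv=(\alpha_1y_1,\ \alpha_2y_1,\ \alpha_1y_2,\ \alpha_2y_2,\ \alpha_1y_3,\ \alpha_2y_3,\ x,\ 0,\dots,0),
$$
with $x,y_1,y_2,y_3\in\Z$. For such a vector, $|\bv|^2$ is the left side of \eqref{eq:quat}. So Lemma~\ref{lem:slice}, with $\Lambda_0=0$, counts the solutions of each of the three equations.
\end{proof}

Since $\SSUM$ is $\NP$-complete, the oracle lets us decide every problem in~$\NP$. A good list of polynomial length exists, and it can be verified in polynomial time. So we can find one bit by bit, asking each time whether the bits chosen so far extend to a good list with norms at most~$X$. Lemma~\ref{lem:good} then gives~$\nu$. This completes the proof of Theorem~\ref{th:ball}. \qed

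\section{Final remarks and open problems}

\subsection{}\label{ss:sharp}
Suppose that $f$ is admissible and semialgebraic over~$\Q$, and that $|J|\le r^{1/3}$. Then $\Sigma_f(r,J)$ can be computed in polynomial time, by the standard linearization argument (cf.~\cite{Elk,LMT}).

Indeed, Taylor's formula gives a rational line which, over~$J$, lies below the curve and within vertical distance $O(r^{-1/3})$ of it. Barvinok's algorithm evaluates the sum for this line. The remaining integer points lie in a parallelogram of area $O(1)$. They are therefore on $O(1)$ parallel lattice lines, which are found by lattice reduction. On each line, the relevant points are described by univariate polynomial inequalities of bounded degree, and are counted by root isolation.

The same argument applies to vertical translates of the curve, with strict or weak inequalities. So it also counts the integer points within a given vertical distance of the curve. For such~$f$, the exponent $\frac13+\delta$ for the length of the interval in Theorems~\ref{th:TMD} and~\ref{th:sums} thus cannot be lowered to~$\frac13$, unless $\PP=\NP$.

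\subsection{}
The interval has to be a part of the input in Theorem~\ref{th:TMD}. If $I$ is fixed, say $I=[1,2]$, and $\mu$ is polynomial in~$p$, then there are only polynomially many instances of each length. Such a problem is not $\NP$-hard unless $\PP=\NP$, by Mahaney's theorem~\cite{Mah}. Our results give no lower bound for it.

The hard cases that we construct need about $5p/12$ extra bits. The worst cases in a fixed interval such as $[1,2]$ are expected to need about~$p$, and the lattice methods of~\cite{SLZ,BH} gain strength as $\mu$ grows.

\begin{question}
Is $\TMD(\exp)$ still $\NP$-hard for $I\subset[1,2]$ and $\mu\ge p$?
\end{question}

\subsection{}
Corollary~\ref{cor:GD} is about partial sums. The complete sums, with $m=\floor{\sqrt n}$, determine the divisor summatory function and the number of integer points in a disk centered at the origin. We do not know whether they are $\SP$-hard. Our arcs occur on every large circle and hyperbola, but with one parameter we cannot separate their contribution from that of the rest of the curve.

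\subsection{}
We expect that randomness can be removed from Theorem~\ref{th:body}, and from Theorem~\ref{th:ball} for $2\le d\le6$. For balls it would suffice to prove deterministic $\NP$-hardness, as in Lemma~\ref{lem:NP}, or to construct Gaussian primes in narrow sectors in deterministic polynomial time.

\begin{thebibliography}{DHKW}

\bibitem[AKS]{AKS} M.~Agrawal, N.~Kayal and N.~Saxena, PRIMES is in P, \emph{Ann. of Math.} \textbf{160} (2004), 781--793.

\bibitem[BMS]{BMS} E.~Bach, G.~Miller and J.~Shallit, Sums of divisors, perfect numbers and factoring, \emph{SIAM J. Comput.} \textbf{15} (1986), 1143--1154.

\bibitem[Bar]{Bar} A.~Barvinok, A polynomial time algorithm for counting integral points in polyhedra when the dimension is fixed, \emph{Math. Oper. Res.} \textbf{19} (1994), 769--779.

\bibitem[BCR]{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, Berlin, 1998.

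\bibitem[BH]{BH} N.~Brisebarre and G.~Hanrot, Integer points close to a transcendental curve: an algorithmic approach, arXiv:2606.04858.

\bibitem[BHMZ]{BHMZ} N.~Brisebarre, G.~Hanrot, J.-M.~Muller and P.~Zimmermann, Correctly rounded evaluation of a function: why, how, and at what cost?, \emph{ACM Comput. Surv.} (2025).

\bibitem[DL]{DL} J.~A.~De~Loera, The many aspects of counting lattice points in polytopes, \emph{Math. Semesterber.} \textbf{52} (2005), 175--195.

\bibitem[DHKW]{DHKW} J.~A.~De~Loera, R.~Hemmecke, M.~K\"oppe and R.~Weismantel, Integer polynomial optimization in fixed dimension, \emph{Math. Oper. Res.} \textbf{31} (2006), 147--153.

\bibitem[Elk]{Elk} N.~D.~Elkies, Rational points near curves and small nonzero $|x^3-y^2|$ via lattice reduction, in \emph{Proc. ANTS-IV}, Springer, 2000, 33--63.

\bibitem[FH]{FH} P.~Faliszewski and L.~Hemaspaandra, The complexity of power-index comparison, \emph{Theoret. Comput. Sci.} \textbf{410} (2009), 101--107.

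\bibitem[GJ]{GJ} M.~R.~Garey and D.~S.~Johnson, \emph{Computers and intractability}, Freeman, San Francisco, 1979.

\bibitem[HG]{HG} R.~Hildebrand and A.~G\"o{\ss}, Complexity of integer programming in reverse convex sets via boundary hyperplane cover, arXiv:2409.05308.

\bibitem[KP]{KP} L.~Khachiyan and L.~Porkolab, Integer optimization on convex semialgebraic sets, \emph{Discrete Comput. Geom.} \textbf{23} (2000), 207--224.

\bibitem[Kub]{Kub} J.~Kubilius, On a problem in the $n$-dimensional analytic theory of numbers, \emph{Vilniaus Valst. Univ. Mokslo Darbai} \textbf{4} (1955), 5--43.

\bibitem[LM]{LM} V.~Lef\`evre and J.-M.~Muller, Worst cases for correct rounding of the elementary functions in double precision, in \emph{Proc. ARITH-15}, IEEE, 2001, 111--118.

\bibitem[LMT]{LMT} V.~Lef\`evre, J.-M.~Muller and A.~Tisserand, Toward correctly rounded transcendentals, \emph{IEEE Trans. Comput.} \textbf{47} (1998), 1235--1243.

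\bibitem[Len]{Len} H.~W.~Lenstra, Jr., Integer programming with a fixed number of variables, \emph{Math. Oper. Res.} \textbf{8} (1983), 538--548.

\bibitem[Mah]{Mah} S.~R.~Mahaney, Sparse complete sets for NP: solution of a conjecture of Berman and Hartmanis, \emph{J. Comput. System Sci.} \textbf{25} (1982), 130--143.

\bibitem[MA]{MA} K.~L.~Manders and L.~Adleman, NP-complete decision problems for binary quadratics, \emph{J. Comput. System Sci.} \textbf{16} (1978), 168--184.

\bibitem[MK]{MK} B.~C.~A.~Morrison and S.~Kourtis, The table maker's quantum search, arXiv:2601.13306.

\bibitem[PS]{PS} O.~Parzanchevski and P.~Sarnak, Super-Golden-Gates for $PU(2)$, \emph{Adv. Math.} \textbf{327} (2018), 869--901.

\bibitem[Ric]{Ric} S.~J.~Ricci, \emph{Local distribution of primes}, Ph.D. thesis, University of Michigan, 1976.

\bibitem[RW]{RW} Z.~Rudnick and E.~Waxman, Angles of Gaussian primes, \emph{Israel J. Math.} \textbf{232} (2019), 159--199.

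\bibitem[Sar]{Sar} N.~T.~Sardari, Complexity of strong approximation on the sphere, \emph{Int. Math. Res. Not.} (2021).

\bibitem[Sla]{Sla} R.~Sladkey, A successive approximation algorithm for computing the divisor summatory function, arXiv:1206.3369.

\bibitem[SLZ]{SLZ} D.~Stehl\'e, V.~Lef\`evre and P.~Zimmermann, Searching worst cases of a one-variable function using lattice reduction, \emph{IEEE Trans. Comput.} \textbf{54} (2005), 340--346.

\bibitem[TCH]{TCH} T.~Tao, E.~Croot and H.~Helfgott, Deterministic methods to find primes, \emph{Math. Comp.} \textbf{81} (2012), 1233--1246.

\end{thebibliography}

\end{document}
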